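\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,xspace}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\problem}[1]{\textup{\textsc{#1}}\xspace}
\newcommand{\Ramsey}{\problem{Ramsey}}
\newcommand{\Pigeon}{\problem{Pigeon}}
\newcommand{\Lonely}{\problem{Lonely}}
\newcommand{\LocalOpt}{\problem{LocalOpt}}
\newcommand{\LongChoice}{\problem{LongChoice}}
\newcommand{\class}[1]{\ensuremath{\mathsf{#1}}\xspace}
\newcommand{\TFNP}{\class{TFNP}}
\newcommand{\FP}{\class{FP}}
\newcommand{\PPP}{\class{PPP}}
\newcommand{\PWPP}{\class{PWPP}}
\newcommand{\PAP}{\class{PAP}}
\newcommand{\PLS}{\class{PLS}}
\newcommand{\PPA}{\class{PPA}}
\newcommand{\PLC}{\class{PLC}}
\newcommand{\B}{\{0,1\}}
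\DeclareMathOperator{\dom}{dom}

\title{Black-Box Ramsey Is Not Turing-Reducible\\ to Pigeonhole Principles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the search problem \Ramsey has no efficient black-box Turing reduction to
multi-collision finding, i.e., to the class \PAP (Polynomial Averaging Principle), even if
oracles for \PLS and for all the classes $\PPA_p$ are available as well.
Previously, many-one reductions were ruled out for collisions of subpolynomial size
(Jain, Li, Robere, and Xun 2024), and it was not known whether \Ramsey lies in \PAP.
It follows that black-box \PLC (Polynomial Long Choice) is not contained in $\FP^{\PPP}$,
which answers a question of Pasarkar, Papadimitriou, and Yannakakis.
Our bound is tight: in a graph on $2^n$ vertices, the largest clique or independent set that
an efficient reduction to these classes can guarantee has size $\Theta(\log^2 n)$,
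whereas Ramsey's theorem guarantees size $\lfloor n/2\rfloor$.
\end{abstract}

\noindent\textbf{Keywords:} TFNP, Ramsey, PPP, PAP, PLC, Turing reduction, separation

\section{Introduction}

Total \class{NP} search problems \cite{MP91} are classified by the principle that guarantees
their solutions. Local search gives \PLS \cite{JPY88}, while counting modulo a prime $p$ and
the pigeonhole principle give $\PPA_p$ and \PPP \cite{Pap94}.
One of the best-known problems to resist this classification is \Ramsey \cite{Kra05}: given a
succinct graph on $2^n$ vertices, find a clique or an independent set of size
$\lfloor n/2\rfloor$.
The textbook proof of totality applies the pigeonhole principle $n$ times in a row.
Pasarkar, Papadimitriou, and Yannakakis \cite{PPY23} abstracted this iteration into the class
\PLC, which contains both \Ramsey and \PPP.
They asked whether the iteration can be carried out by adaptive calls to a pigeonhole oracle,
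that is, whether $\PLC\subseteq\FP^{\PPP}$. The question is recorded as open in \cite{GL25}.

\paragraph{The case of \Ramsey.}
Jain, Li, Robere, and Xun \cite{JLRX24} showed that \Ramsey has no black-box many-one
reduction to \PPP, refuting a conjecture of Goldberg and Papadimitriou in this setting.
They did so by studying the problem of finding $t$ pigeons that share a hole.
For polynomial $t$, this problem defines the class \PAP, and they separated \Ramsey from
every level with subpolynomial $t$.
Their hard graphs encode a multi-collision problem, and so they cannot be hard for \PAP itself.
Indeed, they showed that bipartite Ramsey, with a slightly weakened parameter, belongs to \PAP.
Their separation also concerns a single oracle call. This is a real restriction, because
neither \PPP \cite{FGPR24} nor its weak version \PWPP \cite{Hub26} is Turing-closed in the
black-box setting.

\paragraph{Our result.}
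We remove both restrictions.
Consider a deterministic reduction that accesses the graph only through edge queries and makes
$q$ adaptive steps. In each step, it may ask for a $q$-wise collision, a solution to a counting
problem modulo any prime, or a local optimum, in an instance computed by decision trees of
depth $q$. We even let the local search consult the other two oracles whenever it evaluates
a point.
We prove that such a reduction cannot guarantee a clique or an independent set of size
$(8\log q+6)^2$, however large the graph is (Theorem~\ref{thm:lower}).
Solving \Ramsey therefore requires $q\ge 2^{\Omega(\sqrt n)}$.
Conversely, a polynomial-time algorithm with a \PAP oracle always finds a clique or an
independent set of size $\Omega(\log^2 n)$ (Theorem~\ref{thm:upper}).

The lower bound builds on the idea by which Hub\'a\v{c}ek \cite{Hub26} separated \PWPP from
its Turing closure.
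There, a second function is hidden behind the collisions of a first one, and every query to
the second function is made to reveal the values of the first one at its two endpoints.
A transcript that contains no collision then learns nothing useful about the second function,
and neither does the union of two such transcripts.
We hide \emph{edges} behind collisions.
Vertices are hashed to blocks, and edges between different blocks are copied from a small
Ramsey graph.
We answer a pigeonhole call with transcripts none of which, on its own, sees two new vertices
in one block.
Together they may reveal many such vertices, but no edge between them has been queried.
We are thus free to put a second Ramsey graph inside each block, and later calls are answered
in unused blocks.

Our results are about deterministic black-box reductions.
They leave open randomized reductions, as well as the question from \cite{GL25} whether \PLC is
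contained in $\PPP^{\PPP}$, where pigeonhole calls are nested inside pigeonhole instances.

\subsection{Related Work}

\paragraph{Ramsey's theorem and collision-finding.}
Composing a Ramsey graph with a shrinking function is the standard way to reduce
collision-finding to \Ramsey \cite{Kra05,KNY19,JLRX24}.
In these reductions, a large enough collision already solves the problem being encoded.
Our argument depends on the edges among the colliding vertices.
The resulting graph is a lexicographic product, a construction used in Ramsey theory by
Abbott \cite{Abb72}.
Multi-collision classes were introduced independently in \cite{JLRX24} and \cite{BGS25}.
Mao and Zhang \cite{MZ26} recently separated resistance to $K$-wise and to $(K+1)$-wise
collisions for every constant $K$, and derived separations in \TFNP.
That result concerns collisions of constant size in shrinking functions, whereas our oracle
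returns collisions of polynomial size and needs only one excess pigeon.

\paragraph{Black-box separations and proof complexity.}
Our treatment of each single call adapts a known technique, and we include the proofs.
Lemma~\ref{lem:pigeon} is essentially the argument behind the collision-free
pseudoexpectations of \cite{FGPR24,JLRX24}, with a decision tree built as in \cite{BI87}.
Lemma~\ref{lem:counting} follows the use of Nullstellensatz designs in \cite{BCEIP98}.
Lemma~\ref{lem:local} is the usual minimal-cost argument against local search; see, e.g.,
\cite{CK98}.
What is new is one invariant for \Ramsey that survives all of these calls, in any order.

\section{Preliminaries}

Logarithms are to base $2$. For a graph $G$ and distinct vertices $x,y$, the bit $G(x,y)$
indicates whether they are adjacent. A set of vertices is \emph{homogeneous} if it is a clique
or an independent set. In the following definitions, graphs and maps are given by circuits.

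\begin{definition}[\Ramsey]
Given a graph $G$ on $\B^n$, find a homogeneous set of size $\lfloor n/2\rfloor$.
\end{definition}

\begin{definition}[\Pigeon, \Lonely, and \LocalOpt]
Let $W$ be a finite non-empty set.
\begin{description}
\item[\Pigeon:] Given $t\ge2$ and $C\colon W\to H$ with $|W|>(t-1)|H|$, find $t$ distinct
elements of $W$ with the same image.
\item[\Lonely:] Given a prime $p$ not dividing $|W|$ and a map $C$ from $W$ to subsets of $W$,
find $w,w'\in W$ such that either $C(w)$ is not a $p$-element set containing $w$, or
$w'\in C(w)$ and $C(w')\ne C(w)$.
\item[\LocalOpt:] Given $c\colon W\to\mathbb Z$ and $s\colon W\to W$, find $w\in W$ with
$c(s(w))\ge c(w)$.
\end{description}
\end{definition}

Under many-one reductions, \Pigeon defines \PPP when $t=2$ and \PAP when $t$ is polynomial
\cite{JLRX24}. For fixed $p$, \Lonely defines $\PPA_p$ \cite{GKSZ20}, with $\PPA=\PPA_2$.
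The problem \LocalOpt defines \PLS.

\begin{definition}[\LongChoice and \PLC, \cite{PPY23}]
Given predicates $P_i\colon(\B^n)^{i+2}\to\B$ for $0\le i\le n-2$, find distinct
$a_0,\dots,a_n\in\B^n$ such that, for each $i$, the value $P_i(a_0,\dots,a_i,a_j)$ is the same
for all $j>i$. The class \PLC consists of the total search problems many-one reducible to
this problem.
\end{definition}

We use two published results.

\begin{fact}[Erd\H{o}s \cite{Erd47}]\label{fact:erdos}
For every $N\ge3$, there is a graph on $N$ vertices in which every homogeneous set has size
less than $2\log N$.
\end{fact}

\begin{fact}[Razborov \cite{Raz98}; see also \cite{IPS99}]\label{fact:razborov}
Let $\mathbb F$ be a field and let $X,Y$ be finite sets with $|X|>|Y|$.
Consider the polynomials
\[
1-\sum_{y\in Y}z_{x,y},\qquad z_{x,y}z_{x',y}\quad(x\ne x'),\qquad
z_{x,y}z_{x,y'}\quad(y\ne y').
\]
Every polynomial calculus refutation of this system over $\mathbb F$ has degree at least
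$|Y|/2+1$. In particular, $1$ is not in the linear span of the monomial multiples of these
polynomials that have degree at most $|Y|/2$.
\end{fact}

\section{Homogeneous Sets from Collision-Finding}

We first show what a pigeonhole oracle can achieve.
This section is not needed for the lower bound.

\begin{theorem}\label{thm:upper}
There is a polynomial-time algorithm with a \Pigeon oracle that accesses a graph on $\B^n$
only through edge queries and finds a homogeneous set of size $\Omega(\log^2 n)$.
\end{theorem}

We need a biased form of the argument of Erd\H{o}s and Szekeres \cite{ES35}.

\begin{lemma}[biased greedy search]\label{lem:greedy}
Given a graph on $m$ vertices and a rational $\theta\in(0,1)$, one can find in polynomial time
a clique $K$ and an independent set $I$ with $(1-\theta)^{|K|}\theta^{|I|}\le 1/(m+1)$.
\end{lemma}

\begin{proof}
Start with $K=I=\emptyset$ and with $S$ the whole vertex set.
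While $S\neq\emptyset$, pick $v\in S$ and split $S\setminus\{v\}$ into the neighbors $S_1$
and the non-neighbors $S_0$ of $v$. Then $(|S_1|+1)+(|S_0|+1)=|S|+1$.
If $|S_1|+1\ge(1-\theta)(|S|+1)$, add $v$ to $K$ and replace $S$ by $S_1$.
Otherwise $|S_0|+1\ge\theta(|S|+1)$, and we add $v$ to $I$ and replace $S$ by $S_0$.
This maintains $|S|+1\ge(1-\theta)^{|K|}\theta^{|I|}(m+1)$, and $S$ is empty at the end.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Let $n$ be large and $s=\lfloor\sqrt{n/2}\rfloor$.
We first construct disjoint sets $B_1,\dots,B_s$ of size $s$, in the manner of the reductions
for bipartite Ramsey \cite{KNY19,JLRX24}.
Given $A=B_1\cup\dots\cup B_{j-1}$, map each $x\notin A$ to $(G(a,x))_{a\in A}$.
Since $|A|\le n/2$, we have $2^n-|A|>(s-1)2^{|A|}$, so the oracle returns $s$ vertices with
the same image. They form $B_j$.
Every vertex of an earlier set is then adjacent to all of $B_j$ or to none of it.

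Next, we grow a clique $K^*$ and an independent set $I^*$ from the pool
$S=B_1\cup\dots\cup B_s$, in rounds.
We stop when every $B_j$ has fewer than $\sqrt s$ vertices in $S$.
In a round, let $j$ be the largest index with $|S\cap B_j|\ge\sqrt s$.
Put $S^-=S\cap(B_1\cup\dots\cup B_{j-1})$, and call the vertices of $S\setminus S^-$
\emph{discarded}.
Split $S^-$ into the set $S_1$ of vertices adjacent to all of $B_j$ and the remainder $S_0$.
Let
\[
\theta=\frac{|S_1|+1}{|S^-|+2},\qquad \alpha=\log\frac1\theta,\qquad
\beta=\log\frac1{1-\theta}.
\]
Then $\alpha\beta\le2$. Indeed, by symmetry we may assume $\theta\le1/2$, and then
$\alpha\le1/\theta$ and, by convexity, $\beta\le2\theta$.

Lemma~\ref{lem:greedy}, applied to $S\cap B_j$, gives $K$ and $I$ with
$|K|\beta+|I|\alpha\ge\frac12\log s$.
If $|K|\beta\ge|I|\alpha$, then $|K|\ge(\log s)/(4\beta)\ge\alpha(\log s)/8$.
In this case, we add $K$ to $K^*$, replace $S$ by $S_1$, and say that the round \emph{costs}
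$\alpha$.
Otherwise $|I|\ge\beta(\log s)/8$, and we add $I$ to $I^*$ and replace $S$ by $S_0$, at
cost $\beta$.
The pool remains completely joined to $K^*$ and has no edges to $I^*$, so both sets stay
homogeneous.

Every round adds a vertex, so we are done if there are at least $\sqrt s$ rounds.
Otherwise, at most $2s^{3/2}$ vertices are discarded in total: at most $s$ from each selected
$B_j$, and fewer than $\sqrt s$ from each of the others.
A round of cost $\gamma$ that discards $\delta$ vertices changes $|S|+1$ to
\[
2^{-\gamma}(|S|-\delta+2)\ge 2^{-\gamma}(|S|+1)-\delta .
\]
The final pool has fewer than $s^{3/2}$ vertices.
Hence, the total cost $\kappa$ satisfies $2^{-\kappa}s^2-2s^{3/2}\le s^{3/2}+1$, which gives
$\kappa\ge\frac12\log s-2$.
Therefore, $|K^*|+|I^*|\ge\kappa(\log s)/8=\Omega(\log^2n)$, and we output the larger set.
\end{proof}

\section{Ramsey Is Strictly Harder in the Decision-Tree Model}

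Fix a finite vertex set $V$ and an integer $q\ge2$.
An \emph{edge tree} is a decision tree of depth at most $q$ that queries bits $G(x,y)$ of an
unknown graph $G$ on $V$.

\begin{definition}[depth-$q$ procedures]\label{def:procedure}
\leavevmode
\begin{description}
\item[Basic calls:]
A \emph{pigeonhole call} consists of sets $W,H$, an integer $2\le t\le q$ with
$|W|>(t-1)|H|$, and edge trees $(T_w)_{w\in W}$ with outputs in $H$.
A \emph{counting call} consists of a set $W$, a prime $p$ not dividing $|W|$, and edge trees
$(T_w)_{w\in W}$ that output subsets of $W$.
On a graph $G$, the trees compute an instance of \Pigeon or \Lonely, and an answer is
\emph{valid for $G$} if it solves that instance.
A query to a single bit $G(x,y)$, whose valid answer is that bit, is also a basic call.

\item[Basic procedures:]
A \emph{basic procedure} is a finite tree of depth at most $q$.
Each inner node is labeled by a basic call and has one child for each possible answer.
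Each leaf is labeled by an output.
A \emph{run} is a root-to-leaf path on which identical calls receive identical answers.
It is valid for $G$ if all its answers are.

\item[Local-search calls:]
A \emph{local-search call} consists of a set $W$ and basic procedures $(A_w)_{w\in W}$ with
outputs in $\mathbb Z\times W$.
An answer consists of some $w\in W$, a run of $A_w$ with output $(c,w')$, and a run of
$A_{w'}$ with output $(c',w'')$, where $c'\ge c$ and identical calls in the two runs receive
identical answers. It is valid for $G$ if both runs are.

\item[Procedures:]
A \emph{depth-$q$ procedure} is defined like a basic procedure, except that it may also make
local-search calls.
It \emph{finds homogeneous sets of size $k$} if, for every graph $G$ on $V$, every run valid
for $G$ outputs a homogeneous set of $G$ with at least $k$ vertices.
\end{description}
\end{definition}

All sets $W$ are finite and non-empty, but their size is not restricted.
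If every $A_w$ is an edge tree, a local-search call is an ordinary instance of \LocalOpt.
Consequently, a polynomial-time black-box Turing reduction from \Ramsey to \Pigeon, \Lonely,
and \LocalOpt yields procedures of depth polynomial in $n$.
This holds even if the reduction relies on its oracles answering repeated queries consistently.

\begin{theorem}\label{thm:lower}
Let $q\ge2$. If a depth-$q$ procedure finds homogeneous sets of size $k$ in graphs on $V$, then
\[
k<(8\log q+6)^2 .
\]
\end{theorem}

\paragraph{Roadmap of the lower bound.}
We answer the calls one at a time, and we embed all vertices seen so far into a fixed host
graph that has $\mathrm{poly}(q)$ vertices and no large homogeneous set.
The vertices of the host graph are grouped into blocks.
To answer a basic call, we simulate its edge trees by trees that ask only for the blocks of
the endpoints of each queried edge.
A path of such a tree is good if it puts no two new vertices into one block.
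Consistent good paths can always be embedded together (Lemma~\ref{lem:place}), and every
pigeonhole or counting call has an answer made of such paths (Lemmas~\ref{lem:pigeon}
and~\ref{lem:counting}).
Local search is then handled by choosing a run of minimal cost (Lemma~\ref{lem:local}).
Finally, we embed the output of the procedure as well, which bounds its size.

\paragraph{The host graph and placements.}
Let $N=8q^4$, and let $\Gamma$ be a graph on $[N]$ given by Fact~\ref{fact:erdos}.
The \emph{host graph} $\Gamma^*$ has vertex set $[N]\times[N]$ and
\[
\Gamma^*\bigl((a,b),(a',b')\bigr)=
\begin{cases}
\Gamma(a,a') & \text{if } a\ne a',\\
\Gamma(b,b') & \text{if } a=a'.
\end{cases}
\]
We call $a$ the \emph{block} of $(a,b)$.
A homogeneous set of $\Gamma^*$ meets fewer than $2\log N$ blocks, and it has fewer than
$2\log N$ vertices in each. Its size is therefore less than
\begin{equation}\label{eq:host}
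(2\log N)^2=(8\log q+6)^2 .
\end{equation}

A \emph{placement} is an injective partial map $\varphi$ from $V$ to $[N]\times[N]$, and
$|\varphi|$ is the size of its domain.
A graph $G$ \emph{agrees} with $\varphi$ if $G(x,y)=\Gamma^*(\varphi(x),\varphi(y))$ for all
distinct $x,y\in\dom\varphi$. Every placement has a graph that agrees with it.

To check an answer to a pigeonhole or counting call on $G$, one executes the trees $T_w$ for
the elements $w$ named in the answer. To check an answer to an edge query, one reads that bit.
The \emph{support} of the answer is the set of endpoints of the pairs read during this check.
It has at most $2q^2$ elements.
The support of a run, or of an answer to a local-search call, is the union of the supports of
the answers that it contains.
Thus, a run of a basic procedure has support of size at most $2q^3$.

We say that $\varphi$ \emph{certifies} an answer or a run if, on some graph that agrees with
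$\varphi$, it is valid and its support lies in $\dom\varphi$.
The check then proceeds identically on every graph that agrees with $\varphi$.
Certification is preserved when $\varphi$ is extended, and also when $\varphi$ is restricted
to a set containing the support.

\paragraph{Endpoint-revealing trees.}
Until the end of the proof of Lemma~\ref{lem:basic}, fix a placement $\varphi$ with
$|\varphi|\le4q^4$.
Let $X=V\setminus\dom\varphi$, and let $Y\subseteq[N]$ be the set of blocks not used by
$\varphi$. Then $|Y|\ge4q^4$.

A \emph{block tree} is a decision tree that queries values $h(x)\in Y$ for $x\in X$ and never
repeats a query on a path.
We identify each root-to-leaf path with the partial map from $X$ to $Y$ that it reveals.
Partial maps are \emph{consistent} if they agree on their common domain.
Note that two different paths of one tree are inconsistent.

Given an edge tree $T$, we define a block tree $T^\varphi$ of depth at most $d=2q$ that
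simulates $T$.
When $T$ queries $G(x,y)$, the tree $T^\varphi$ first queries $h$ at those of $x,y$ that lie
in $X$ and have not been queried yet.
Each endpoint now has a block, given by $\varphi$ or by $h$, and the simulation continues with
the following answer.
\begin{enumerate}
\item If $x,y\in\dom\varphi$, the answer is $\Gamma^*(\varphi(x),\varphi(y))$.
\item Otherwise, if their blocks $a,a'$ differ, the answer is $\Gamma(a,a')$.
\item Otherwise, the answer is $0$.
\end{enumerate}
The output of $T^\varphi$ is that of the simulated execution.

\begin{definition}[tainted paths]
A path of a block tree is \emph{tainted} if it is not injective, and \emph{good} otherwise.
\end{definition}

The blocks in $Y$ are not used by $\varphi$, so the third rule applies only when $x,y\in X$ and
$h(x)=h(y)$. In particular, it never applies on a good path.
This is why several good paths can be combined even when their union contains collisions.

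\begin{lemma}[consistent good paths can be placed]\label{lem:place}
Let $T_1,\dots,T_j$ be edge trees, where $j\le q$, and let $\pi_i$ be a good path of
$T_i^\varphi$ for each $i$. Assume that these paths are pairwise consistent.
Then there is a placement $\psi\supseteq\varphi$ with $|\psi|\le|\varphi|+2q^2$ such that, on
every graph that agrees with $\psi$, each $T_i$ queries only pairs inside $\dom\psi$ and
returns the output of $\pi_i$.
\end{lemma}

\begin{proof}
Let $h=\pi_1\cup\dots\cup\pi_j$. This is a partial map defined on at most $jd\le2q^2$ vertices.
Each $\pi_i$ is injective, so every fiber of $h$ has at most $j\le N$ elements.
Number the elements of each fiber by distinct elements $\ell(x)\in[N]$, and extend $\varphi$ by
$\psi(x)=(h(x),\ell(x))$.
The map $\psi$ is injective because $\varphi$ uses no block in $Y$.

Consider a query $G(x,y)$ simulated along $\pi_i$. Both endpoints lie in $\dom\psi$.
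As $\pi_i$ is good, the query was answered by the first or the second rule, and in both cases
the answer equals $\Gamma^*(\psi(x),\psi(y))$.
So, on a graph that agrees with $\psi$, the tree $T_i$ follows the simulated execution.
\end{proof}

\paragraph{Weights on good paths.}
It remains to find answers that consist of good paths.
Discarding the tainted pigeons, as in \cite{Hub26}, is not an option here, since a call may have
a single excess pigeon. We use weights that vanish on tainted paths instead.

A \emph{weighting of degree $D$} over a field assigns a field element $\Lambda(\rho)$ to every
partial map $\rho$ from $X$ to $Y$ with $|\rho|\le D$, subject to three conditions:
$\Lambda(\emptyset)=1$; $\Lambda(\rho)=0$ if $\rho$ is not injective; and
\[
\Lambda(\rho)=\sum_{y\in Y}\Lambda\bigl(\rho\cup\{x\mapsto y\}\bigr)
\qquad\text{whenever }|\rho|<D\text{ and }x\in X\setminus\dom\rho .
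\]
We put $\Lambda(\rho\cup\pi)=0$ if $\rho$ and $\pi$ are inconsistent.
Every block tree $S$ of depth at most $D-|\rho|$ satisfies
\begin{equation}\label{eq:tree}
\Lambda(\rho)=\sum_{\pi\text{ path of }S}\Lambda(\rho\cup\pi).
\end{equation}
This follows by induction on the depth. If the vertex queried at the root is in $\dom\rho$,
only one subtree contributes, and otherwise we apply the third condition.

\begin{lemma}[existence of weightings]\label{lem:weights}
There is a non-negative real weighting $\mu$ of degree $|Y|$.
Over every field, there is a weighting of degree $D$ for every $D\le|Y|/2$.
\end{lemma}

\begin{proof}
For the first claim, let $\mu(\rho)=\prod_{i=0}^{|\rho|-1}(|Y|-i)^{-1}$ for injective $\rho$,
and let $\mu(\rho)=0$ otherwise.
An injective $\rho$ has exactly $|Y|-|\rho|$ injective extensions to a given new vertex, so
the third condition holds.

For the second claim, suppose first that $|X|\le|Y|$. Fix an injection $h\colon X\to Y$, and let
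$\Lambda(\rho)$ be $1$ if $\rho\subseteq h$ and $0$ otherwise.
If $|X|>|Y|$, Fact~\ref{fact:razborov} gives a linear functional $L$ on polynomials of degree at
most $D$ that satisfies $L(1)=1$ and vanishes on all monomial multiples of the listed
polynomials up to that degree.
Then $\Lambda(\rho)=L\bigl(\prod_{x\in\dom\rho}z_{x,\rho(x)}\bigr)$ is a weighting.
\end{proof}

\begin{lemma}[existence of a good multi-collision]\label{lem:pigeon}
For every pigeonhole call, there are distinct $w_1,\dots,w_t\in W$ and pairwise consistent good
paths of $T_{w_1}^\varphi,\dots,T_{w_t}^\varphi$ that all have the same output.
\end{lemma}

\begin{proof}
By \eqref{eq:tree}, the good paths of each $T_w^\varphi$ have total $\mu$-weight $1$.
Since $|W|>(t-1)|H|$, there is a hole $z\in H$ for which the family
\[
\mathcal F=\{(w,\pi):\pi\text{ is a good path of }T_w^\varphi\text{ with output }z\}
\]
satisfies $\sum_{(w,\pi)\in\mathcal F}\mu(\pi)>t-1$.
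Distinct members of $\mathcal F$ with consistent paths have distinct elements $w$.
It thus suffices to find $t$ pairwise consistent members. Suppose that there are none.

We build a block tree $S$ in $d$ phases. Let $\sigma$ be the partial map revealed so far, and
call a member $(w,\pi)$ \emph{open} if $\pi$ is consistent with $\sigma$ but
$\pi\not\subseteq\sigma$.
In each phase, choose a maximal set $\mathcal M$ of pairwise consistent open members, and query
all vertices on their paths that have not been queried yet.
By assumption $|\mathcal M|\le t-1$, so $S$ has depth at most $(t-1)d^2$.

Each phase queries a new vertex on the path of every open member.
This is clear for members of $\mathcal M$.
Any other open member disagrees with a member of $\mathcal M$ at some vertex, by maximality.
That vertex is outside $\dom\sigma$, because both members are consistent with $\sigma$.
Paths in $\mathcal F$ have at most $d$ vertices, so no member is open after $d$ phases.

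Hence, for every path $\sigma$ of $S$, each member of $\mathcal F$ is either contained in
$\sigma$ or inconsistent with it. Those contained in $\sigma$ are pairwise consistent, so there
are at most $t-1$ of them.
Since $d+(t-1)d^2\le td^2\le4q^3\le|Y|$, we may apply \eqref{eq:tree} to $S$ and obtain
\[
\sum_{(w,\pi)\in\mathcal F}\mu(\pi)
=\sum_{\sigma\text{ path of }S}\ \sum_{(w,\pi)\in\mathcal F}\mu(\pi\cup\sigma)
\le(t-1)\sum_{\sigma\text{ path of }S}\mu(\sigma)=t-1 .
\]
This contradicts the choice of $z$.
\end{proof}

\begin{lemma}[existence of a good answer to a counting call]\label{lem:counting}
For every counting call, there are $w,w'\in W$ and consistent good paths of $T_w^\varphi$ and
$T_{w'}^\varphi$, with outputs $Q$ and $Q'$, such that either $Q$ is not a $p$-element set
containing $w$, or $w'\in Q$ and $Q'\ne Q$.
\end{lemma}

\begin{proof}
Suppose not. Taking $w'=w$ and the same path twice, we see that every good path of
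$T_w^\varphi$ outputs a $p$-element set containing $w$.
Since $2d\le|Y|/2$, Lemma~\ref{lem:weights} gives a weighting $\Lambda$ of degree $2d$ over
$\mathbb F_p$.
For a $p$-element set $Q\subseteq W$ and $w\in Q$, let $\Pi(w,Q)$ be the set of good paths of
$T_w^\varphi$ with output $Q$, and let $\lambda(w,Q)=\sum_{\pi\in\Pi(w,Q)}\Lambda(\pi)$.

Let $w'\in Q$, and expand each $\Lambda(\pi)$ in this sum along $T_{w'}^\varphi$ using
\eqref{eq:tree}.
A term $\Lambda(\pi\cup\pi')$ can be non-zero only if $\pi'$ is good and consistent with $\pi$.
By our supposition, $\pi'$ then has output $Q$. Therefore,
\[
\lambda(w,Q)=\sum_{\pi\in\Pi(w,Q)}\ \sum_{\pi'\in\Pi(w',Q)}\Lambda(\pi\cup\pi') .
\]
The right-hand side is symmetric in $w$ and $w'$, so $\lambda(w,Q)$ is the same for all $p$
elements $w\in Q$. Applying \eqref{eq:tree} once more, we get, in $\mathbb F_p$,
\[
|W|=\sum_{w\in W}\ \sum_{\pi\text{ path of }T_w^\varphi}\Lambda(\pi)
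=\sum_{Q}\sum_{w\in Q}\lambda(w,Q)=0 .
\]
This is impossible, as $p$ does not divide $|W|$.
\end{proof}

We can now answer each kind of call while maintaining a placement.

\begin{lemma}[answering a basic call]\label{lem:basic}
If $|\varphi|\le4q^4$, then every basic call has an answer certified by a placement
$\psi\supseteq\varphi$ with $|\psi|\le|\varphi|+2q^2$.
\end{lemma}

\begin{proof}
For an edge query, place its unplaced endpoints at any unused vertices of $\Gamma^*$.
For a pigeonhole call, apply Lemma~\ref{lem:place} to the $t\le q$ paths from
Lemma~\ref{lem:pigeon}.
For a counting call, apply it to the two paths from Lemma~\ref{lem:counting}.
\end{proof}

\begin{lemma}[answering a local-search call]\label{lem:local}
If $\varphi$ is a placement with $|\varphi|\le4q^4-4q^3$, then every local-search call has an
answer certified by a placement $\psi'\supseteq\varphi$ with $|\psi'|\le|\varphi|+4q^3$.
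\end{lemma}

\begin{proof}
A \emph{candidate} is a triple $(w,R,\psi)$, where $R$ is a run of $A_w$ certified by a placement
$\psi\supseteq\varphi$ with $|\psi|\le|\varphi|+2q^3$.
Candidates exist: walk down any $A_w$, answering new calls by Lemma~\ref{lem:basic} and
repeated calls as before.
Choose a candidate $(w,R,\psi)$ whose output $(c,w')$ has the smallest value of $c$.

Starting from $\psi$, walk down $A_{w'}$ in the same way, also reusing the answers given in $R$.
The placement has at most $|\varphi|+4q^3\le4q^4$ vertices throughout, so
Lemma~\ref{lem:basic} applies at each step.
We obtain a run $R'$ with some output $(c',w'')$ and a placement $\psi'\supseteq\psi$ that
certifies both $R$ and $R'$.

Let $\chi$ be the restriction of $\psi'$ to the union of $\dom\varphi$ and the support of $R'$.
Then $\chi$ extends $\varphi$, certifies $R'$, and satisfies $|\chi|\le|\varphi|+2q^3$.
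So $(w',R',\chi)$ is a candidate, and $c'\ge c$ by minimality.
Hence, $(w,R,R')$ is an answer certified by $\psi'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Suppose that $k\ge(2\log N)^2$.
Start at the root of the procedure with the empty placement.
Answer a repeated call as before, and answer a new call by Lemma~\ref{lem:basic} or
Lemma~\ref{lem:local}.
Each step places at most $4q^3$ new vertices.
Before each of the at most $q$ steps, the placement therefore has at most $4q^4-4q^3$ vertices,
as the lemmas require.
We reach a leaf with a placement $\varphi$ that certifies the entire run and satisfies
$|\varphi|\le4q^4=N/2$.

This run is valid for some graph, so its output contains a set $Z$ of exactly
$\lceil(2\log N)^2\rceil$ vertices.
Since $N/2+|Z|\le N^2$, we can extend $\varphi$ to a placement $\psi$ that is defined on all
of $Z$.
Let $G$ be a graph that agrees with $\psi$.
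The run is valid for $G$, so $Z$ is homogeneous in $G$.
But then $\psi(Z)$ is a homogeneous set of $\Gamma^*$ with at least $(2\log N)^2$ vertices,
contrary to the bound \eqref{eq:host}.
\end{proof}

For $q$ polynomial in $n$, Theorem~\ref{thm:lower} gives $k=O(\log^2n)$, which matches
Theorem~\ref{thm:upper}.
For $k=\lfloor n/2\rfloor$, it gives $q\ge2^{\Omega(\sqrt n)}$.

The bound transfers to \LongChoice through the reduction of \cite{PPY23}.
Put $P_i(a_0,\dots,a_i,x)=G(a_i,x)$, with value $0$ if $x=a_i$.
In any solution, each of $a_0,\dots,a_{n-2}$ is adjacent to all later elements or to none of
them. At least $\lfloor n/2\rfloor$ of these vertices are of the same kind, and they form a
homogeneous set.
Every predicate value costs at most one edge query, so an efficient black-box Turing reduction
for \LongChoice would give one for \Ramsey. We arrive at the following separations.

\begin{corollary}
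In the black-box setting, neither \Ramsey nor \LongChoice is Turing-reducible to problems in
\PAP, \PLS, and the classes $\PPA_p$, even when all of these oracles are available together.
In particular,
\[
\Ramsey\notin\PAP,\qquad \Ramsey\notin\FP^{\PAP},\qquad\text{and}\qquad
\PLC\not\subseteq\FP^{\PPP}.
\]
\end{corollary}

\end{document}
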